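\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{mydef}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}

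\title{\sffamily\bfseries The minimalist conjecture for $p$-groups\\ and fair counting functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite $p$-group, with $p = 2$ allowed, and order the $G$-extensions of a number field by product of ramified primes. For every abelian variety, and more generally for every semisimple geometric $p$-adic Galois representation, we show that the non-cyclotomic twists have minimal Selmer rank in $100\%$ of these extensions.
\end{abstract}

\section{Introduction}
\subsection{The minimalist conjecture}
One reason to count number fields is to find out what the arithmetic of a typical field looks like. For ranks, the model statement is Goldfeld's conjecture \cite{Goldfeld}, according to which almost all quadratic twists of an elliptic curve over $\Q$ have rank $0$ or $1$. For other Galois groups one expects the same principle to hold: points appear only when the sign of a functional equation asks for them.

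\begin{conjecture}[Folklore]
\label{cMin}
Let $A$ be an elliptic curve without complex multiplication over a number field $k$, and let $\rho$ be an irreducible representation of a finite group $G$. Consider a natural family of $G$-extensions $L/k$ in which the field cut out by $\rho$ varies. Then, for $100\%$ of $L$, the representation $\rho$ occurs at most once in $A(L) \otimes \mathbb{C}$, and it does not occur unless it is orthogonal.
\end{conjecture}

\subsection{Fair counting functions}
Ordering by discriminant is unsuitable here, since a positive proportion of the fields may then contain a given subfield. We use the product of ramified primes, the main example of a fair counting function in the sense of Wood \cite{Wood}. Write $\ff(\psi)$ for the norm of the product of the finite places that ramify in $\psi$, write $k(\psi)$ for the field cut out by $\psi$, and put
\[
\cF(X) := \{\psi \in \mathrm{Epi}(G_k, G) : \ff(\psi) \leq X\}.
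\]
A property holds for $100\%$ of $\psi$ if it fails for $o(|\cF(X)|)$ elements of $\cF(X)$.

Koymans and Pagano \cite{KP} discovered that even in this ordering the extensions containing a fixed cyclotomic subfield can be unexpectedly abundant. We must therefore set aside the twists that come from such subfields. From now on $G$ is a non-trivial finite $p$-group and $k_\infty := k(\mu_{p^\infty})$. We call $\rho \circ \psi$ \emph{cyclotomic} if it is trivial on $G_{k_\infty}$. For irreducible $\rho$ this can only happen in dimension one.

\subsection{Results}
For a $p$-adic representation $W$ of $G_k$, let $W^\vee := W^\ast(1)$ and let $H^1_f(k, W)$ be the Bloch--Kato Selmer group \cite{BK}. We call $W$ \emph{symplectic} if there is an alternating isomorphism $W \cong W^\vee$.

\begin{theorem}
\label{tMain}
Let $k$ be a number field, $p$ a prime and $G$ a finite $p$-group. Let $V$ be a semisimple representation of $G_k$ over $\overline{\Q}_p$ that is unramified almost everywhere and de Rham above $p$. Then $100\%$ of $\psi$ have the following property. For every irreducible representation $\rho$ of $G$ with $\rho \circ \psi$ not cyclotomic, and every irreducible constituent $W$ of $V \otimes (\rho \circ \psi)$, either
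\begin{itemize}
\item one of $H^1_f(k, W)$ and $H^1_f(k, W^\vee)$ is zero, or
\item $W$ is symplectic and $\dim H^1_f(k, W) = 1$.
\end{itemize}
\end{theorem}

Global duality computes the difference of the two dimensions in local terms. So the theorem determines both of them, up to a parity in the symplectic case. It is unconditional, and nothing is assumed about the reduction of $V$ modulo $p$. For abelian varieties it reads as follows.

\begin{theorem}
\label{tAV}
Let $A/k$ be an abelian variety and let $G$ be a finite $p$-group. The following holds for $100\%$ of $\psi$, with $L := k(\psi)$.
\begin{enumerate}
\item[(a)] Suppose that $p = 2$ and $\mathrm{End}(A_{\overline{k}}) = \Z$. Then an irreducible $\rho$ with $\rho \circ \psi$ not cyclotomic occurs at most once in $H^1_f(L, V_2A) \otimes \overline{\Q}_2$, and it does not occur unless it is orthogonal. The same is true for $A(L) \otimes \mathbb{C}$.
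\item[(b)] Suppose that $p$ is odd. Then the $p^\infty$-Selmer corank and the Mordell--Weil rank of $A$ over $L$ are equal to those over $L \cap k_\infty$.
\end{enumerate}
\end{theorem}

This proves Conjecture \ref{cMin}, in the fair ordering, for all groups of prime power order. For instance, let $A$ be as in (a). Then $A$ gains no rank from the quadratic subfield in $100\%$ of cyclic quartic fields, and none from the biquadratic subfield in $100\%$ of quaternion fields. In $100\%$ of dihedral octic fields the gain from the biquadratic subfield is $0$ or $2$.

To prove a statement about $100\%$ of $\psi$ we have to know how large $\cF(X)$ is. Put $P(\psi) := \psi(G_{k_\infty})$. Let $\beta(\psi)$ be the number of orbits of $G_k$ on $P(\psi) - \{1\}$, where $\sigma$ acts by $g \mapsto \psi(\sigma) g^{1/\cyc(\sigma)} \psi(\sigma)^{-1}$. This is the kind of orbit count that corrects Malle's exponent in \cite{KP}. Let $\beta$ be the maximum of $\beta(\psi)$ over $\mathrm{Epi}(G_k, G)$. This set is non-empty by Shafarevich's theorem, and twisting by a central character shows that $\beta \geq 1$.

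\begin{theorem}
\label{tCount}
We have $|\cF(X)| = X (\log X)^{\beta - 1 + o(1)}$.
\end{theorem}

We do not obtain the leading constant in this count. Nor do we determine how often each parity occurs in Theorem \ref{tMain}, and we prove nothing about $L$-values.

\subsection{Comparison with previous results}
The closest work is that of Smith \cite{Smith1, Smith2}. He finds the distribution of $p^\infty$-Selmer groups in cyclic twist families under technical conditions, and he shows that $100\%$ of the quadratic twists of any elliptic curve over $\Q$ have $2^\infty$-Selmer corank at most $1$. A $2$-converse theorem, which turns this into a statement on analytic ranks, is given in the preprint \cite{OpenAI}. Smith's results are more precise than ours where they apply. However, they concern twists of a fixed module by characters, and they exclude certain extra automorphisms of its torsion; see \cite[Section 1.2]{Smith2} for elliptic curves over number fields that are left open for this reason. In our families the twists are non-abelian and the reduction modulo $p$ varies with $\psi$.

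Other results on rank growth include
\begin{itemize}
\item Mazur--Rubin \cite{MR}, who construct infinitely many cyclic extensions without new points,
\item Fischer--Nordentoft \cite{FN}, on rank stability of modular abelian varieties in abelian extensions whose degree has only large prime factors,
\item Keliher--Park \cite{KePa}, on Selmer ranks in cyclic extensions of prime degree under the extended Riemann hypothesis,
\item Lemke Oliver--Thorne \cite{LOT}, who construct many $S_n$-fields in which the rank grows.
\end{itemize}
For twists by characters of odd prime order, David--Fearnley--Kisilevsky \cite{DFK} make finer predictions. On the counting side, Theorem \ref{tCount} should be compared with the asymptotics of \cite{AB, KPnil, Wood} for special classes of groups and with the conjectures of \cite{KP, LS}.

\subsection{Overview of the paper}
In Section \ref{sPar} we lift every homomorphism to a free group, using a presentation in the style of Koch \cite{Koch}. The conditions for a lift to define a number field then become polynomial in the set of ramified primes. We combine this with the box norm inequality and with the Chebotarev theorem of Lemke Oliver--Smith \cite{LOS} to get a multilinear estimate that saves more than any power of $\log X$. A trilinear estimate of this nature is due to Koymans--Smith \cite{KS}.

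Sections \ref{sUpper} and \ref{sLower} prove Theorem \ref{tCount}. The lower bound runs the Scholz--Reichardt construction while keeping a Brauer--Manin invariant equal to zero, an idea taken from Harpaz--Wittenberg \cite{HW}. The two bounds show in Section \ref{sSelmer} that Selmer cocycles typically ramify in every permitted way.

The heart of the paper is Proposition \ref{pKey}, which shows that the Cassels--Tate--Flach pairing \cite{Flach} of a Selmer cocycle with itself oscillates. Like Smith, we sum the pairing over a cube of twists. We evaluate the sum as an arithmetic Chern--Simons invariant \cite{CS}. For $p = 2$ the expected leading term cancels, and we recover the next one with a form of the Evens norm \cite{Evens}. Section \ref{sProofs} deduces Theorems \ref{tMain} and \ref{tAV}.

\section{The parametrization}
\label{sPar}
We write $G_v$ for a decomposition group, $\Nm$ for the norm of an ideal, $\omega$ for its number of prime factors, and $e(t) := \exp(2 \pi i t)$. Cochains are continuous and normalized. We use three standard facts \cite{NSW} without comment. The groups $H^2(k, \Z/p)$ and $H^2(k, \mu_p)$ satisfy the Hasse principle. We have $H^3(k, \overline{k}^\times) = 0$. A $2$-cocycle of $G_v$ with finite coefficients is a coboundary if it factors through the unramified quotient.

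\subsection{Generators and relations}
Fix a finite Galois extension $K_0/k$ containing $\mu_p$. Let $K_0(p)$ be its maximal pro-$p$ extension and put $\Pi := \Gal(K_0(p)/k)$. Fix a finite set $S_0$ of places containing those above $p\infty$ and those ramified in $K_0$. By Poitou--Tate duality we may take $S_0$ so large that the following holds for $M \in \{\Z/p, \mu_p\}$ and $q \notin S_0$:
\begin{equation}
\label{eS0}
\begin{gathered}
\text{every class in } H^1(G_q, M) \text{ agrees on inertia} \\
\text{with a global class unramified outside } S_0 \cup \{q\}.
\end{gathered}
\end{equation}
From now on a \emph{prime} is a place outside $S_0$.

For each prime $q$ fix a generator of tame inertia and a Frobenius element in $\Gal(\overline{k}_q/k_q)$. An embedding $\overline{k} \to \overline{k}_q$ sends them to $\Pi$. The quotient of $\Pi$ by the inertia groups at all primes is finitely generated, and we fix lifts of $d$ generators. By the Frattini argument, these lifts and one inertia generator for each prime generate $\Pi$. Hence the free profinite group on letters $\gamma_1, \dots, \gamma_d$ and $(\sigma_q)_q$ surjects onto $\Pi$. Let $F$ be its largest quotient in which the kernel of the map to $\Gal(K_0/k)$ is pro-$p$.

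Choose lifts $y_q \in F$ of the Frobenius elements. We call $\sigma_q, y_q$ the \emph{local generators} at $q$, and $y_q \sigma_q y_q^{-1} \sigma_q^{-\Nm q}$ the \emph{tame relator} at $q$. For $v \in S_0$, the local generators are lifts of finitely many generators of the image of $G_v$.

A \emph{labelling} is a homomorphism $\varphi$ from $F$ to a finite group $E$. Its \emph{labels} are the $\varphi(\gamma_i)$ and $\varphi(\sigma_q)$, and its \emph{support} is the set (or the product) of the $q$ with $\varphi(\sigma_q) \neq 1$. If $E$ is an extension of $\Gal(K_0/k)$ by a $p$-group, then the labels may be prescribed freely in the appropriate cosets.

\begin{lemma}
\label{lRel}
The kernel of $F \to \Pi$ is normally generated by the tame relators and $O(1)$ further relators, uniformly in the choices made.
\end{lemma}

\begin{proof}
Let $F'$ be the quotient of $F$ by the tame relators and let $R := \ker(F' \to \Pi)$. Let $F'_0$ and $\Pi_0$ be the kernels of the maps from $F'$ and $\Pi$ to $\Gal(K_0/k)$. With coefficients in $\Z/p$ we have an exact sequence
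\[
0 \to H^1(\Pi_0) \to H^1(F'_0) \to H^1(R)^{F'_0} \to H^2(\Pi_0) \to H^2(F'_0),
\]
and it suffices to bound the middle term. For every prime $q$ the map $G_q \to \Pi$ lifts to $F'$. So the kernel of the last arrow consists of Brauer classes of $K_0$ that are locally trivial outside $S_0$, and it is bounded.

Next, evaluate $H^1(F'_0)$ at one conjugate of $\sigma_q$ for each place of $K_0$ above each prime $q$. By the tame relations, an element of the kernel vanishes at all conjugates of all $\sigma_q$, so the kernel is bounded. On $H^1(\Pi_0) = K_0^\times/K_0^{\times p}$ this evaluation is the valuation map, whose cokernel is finite. Hence $H^1(\Pi_0)$ has bounded index in $H^1(F'_0)$.
\end{proof}

\subsection{Equidistribution of Frobenius}
Fix $\delta \in (0, 1)$, let $X$ be large, and put
\[
Y := \exp((\log X)^\delta), \qquad \cL := \exp((\log \log X)^6).
\]
A prime is \emph{large} if its norm exceeds $Y$. A quantity is \emph{tiny} if it is $O(\exp(-(\log X)^c))$ for some $c > 0$. Thus $\cL^{O(1)}$ times a tiny quantity is tiny. Implied constants may depend on all data that are fixed as $X \to \infty$.

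Fix a bound $h$ that exceeds the degrees of the fields to which we apply the following result. Lemke Oliver and Smith \cite[Section 1.2]{LOS} prove that there is a set of Galois extensions of $k$ of degree at most $h$, called \emph{bad}, with two properties. Only $O(Q^{1/4})$ bad fields have $\ff \leq Q$. For any other field of degree at most $h$, each non-trivial faithful irreducible character $\chi$ of the Galois group satisfies
\begin{equation}
\label{eCheb}
\sum_{\Nm q \leq t} \chi(\mathrm{Frob}_q) \ll t \exp(-c \sqrt{\log t})
\end{equation}
once $t$ exceeds a fixed power of the logarithm of the discriminant. (We take their $\epsilon$ small in terms of $h$, and use that the discriminant is $O(\ff^h)$.) All our fields have $\log \ff \ll (\log X)^2$, so this range includes $t \geq Y$. If $\ff \leq (\log X)^A$ with $A$ fixed, then (\ref{eCheb}) holds for $t \geq Y$ even for bad fields, by \cite{LO} and the bounds of Stark and Siegel for exceptional zeros.

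Call a set $S$ of primes \emph{$D$-good} if no bad field with $\ff \geq D$ is unramified outside $S \cup S_0$. Summing over the bad fields gives
\begin{equation}
\label{eGood}
|\{\fa : \Nm \fa \leq Q, \text{ the set of primes dividing } \fa \text{ is not } D\text{-good}\}| \ll Q D^{-1/2}.
\end{equation}

\begin{lemma}
\label{lRandom}
For large $X$, the embeddings and the lifts $y_q$ can be chosen with the following property. Let $\Phi: F \twoheadrightarrow H$ be a labelling with $|H| \leq h$, supported on $O(\log X)$ primes of norm at most $2X$. Let $\overline{H}$ be the largest quotient of $H$ on which $\Phi$ factors through $\Pi$. Then, for all $f: H \to \mathbb{C}$ with $|f| \leq 1$ and all $Y \leq t \leq 2X$,
\[
\sum_{\Nm q \leq t} f(\Phi(y_q)) = \sum_{\chi \in \mathrm{Irr}(\overline{H})} \langle f, \chi \rangle_H \sum_{\Nm q \leq t} \chi(\mathrm{Frob}_q) + O(t^{2/3}).
\]
\end{lemma}

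\begin{proof}
Choose the embeddings, and then the lifts, independently according to Haar measure. The group $F$ does not depend on these choices. Fix $\Phi$ and condition on the embeddings at its support. They determine $\overline{H}$ and the map $\Pi \to \overline{H}$. For the remaining $q$, the elements $\Phi(y_q)$ are then independent, and each is uniform on the preimage of the Frobenius class. The main term is the expected value. By Hoeffding's inequality the estimate fails with probability $O(\exp(-c Y^{1/3}))$ for given $f$ and $t$. We may take $f$ to be an indicator function and $t$ an integer, and then there are only $\exp(O((\log X)^2))$ triples $(\Phi, f, t)$.
\end{proof}

We make such a choice for each $X$.

\subsection{Cancellation on boxes}
Fix $m \geq 1$ and $X' \leq X$. Cut $(Y, \infty)$ into intervals $(t, t + t/\cL]$. A \emph{box} is a product $\fX = \fX_0 \times \dots \times \fX_m$, where each $\fX_i$ is the set of primes with norm in one of these intervals. For a squarefree ideal $\fm$, call $(\fm, \fX)$ \emph{regular} if
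\begin{itemize}
\item $\Nm(\fm x_0 \cdots x_m) \leq X'$ for all $x \in \fX$, and
\item the primes in $\fm, x, x', x''$ form a $Y$-good set for all but a proportion $Y^{-1/4}$ of the triples $(x, x', x'') \in \fX^3$.
\end{itemize}
Tuples in which two of the primes coincide form a tiny proportion, and we ignore them.

\begin{lemma}
\label{lBox}
All but $O(X \cL^{-1/2})$ of the tuples $(\fm, x_0, \dots, x_m)$ with the $x_i$ large and $\Nm(\fm x_0 \cdots x_m) \leq X'$ belong to a regular pair.
\end{lemma}

\begin{proof}
An ideal of norm $X^{O(1)}$ has $(\log X)^{O(1)}$ factorizations of the shapes considered here. So the boxes that cross the boundary contribute $O(X \cL^{-1} (\log X)^{O(1)})$. If the intervals of $\fX$ start at $t_0, \dots, t_m$, the prime ideal theorem gives $|\fX| \geq \cL^{-O(1)} \prod t_i$. Apply (\ref{eGood}) to the ideals $\fm \prod x_i x_i' x_i''$. It shows that at most $Y^{-1/4} \cL^{O(1)} X/|\fX|$ ideals $\fm$ violate the second condition. Finally, there are $\cL^{O(1)}$ boxes.
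\end{proof}

A \emph{statistic} is a function on $\fX$ that is independent of at least one coordinate. A function on $\fX$ has \emph{lower order} if it is determined by a family of statistics that jointly take $\cL^{O(1)}$ values. A bounded function of lower order is a sum of $\cL^{O(1)}$ products $u_0 \cdots u_m$, with $u_i$ bounded and independent of $x_i$.

Such functions arise as follows. Let $N$ be a normal subgroup of $E$, with lower central series $N = N_1 \supseteq N_2 \supseteq \dots$. Fix labels in $E$ at the $\gamma_i$ and at $\fm$, and fix $g_0, \dots, g_m \in N$. For $I \subseteq \{0, \dots, m\}$, let $\varphi_{x, I}$ be the labelling that has in addition the label $g_i$ at $x_i$ for each $i \in I$. We drop $I$ from the notation when it is the full set.

\begin{lemma}
\label{lPoly}
Order the subsets of $\{0, \dots, m\}$ compatibly with inclusion. For $y \in F$ we have
\[
\varphi_{x, I}(y) = \varphi_{x, \varnothing}(y) \prod_{\varnothing \neq J \subseteq I} n_J,
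\]
where $n_J \in N_{|J|}$ depends only on $y$ and $(x_i)_{i \in J}$.
\end{lemma}

\begin{proof}
The tuples $(g \prod_{\varnothing \neq J \subseteq I} n_J)_I$ with $g \in E$ and $n_J \in N_{|J|}$ form a group, because $[N_{|J|}, N_{|J'|}] \subseteq N_{|J \cup J'|}$. This is the cube group of Host and Kra, see \cite[Appendix E]{GT}. It contains the images of the generators of $F$ under $(\varphi_{x, I})_I$. The element $n_J$ is determined by the $\varphi_{x, I}(y)$ with $I \subseteq J$.
\end{proof}

\begin{proposition}
\label{pOsc}
Let $(\fm, \fX)$ be regular and let $f$ be a bounded function on a group $H$ of bounded order. For each $x' \in \fX$ let $u_{x'}$ be a bounded function of lower order on $\fX$. For each $x'$ and each $r = (x_1, \dots, x_m)$ let $\Psi_{x', r}: F \to H$ be a labelling supported on the primes in $\fm, x', r$. Assume the following whenever $u_{x'}(\cdot, r) \neq 0$.
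\begin{quote}
There is an iterated commutator of conjugates of $\sigma_{x_1}, \dots, \sigma_{x_m}$, involving each of them, whose image $z \in H$ satisfies $f(gz) = \lambda f(g)$ for all $g \in H$ and some $\lambda \neq 1$.
\end{quote}
Then the mean of $u_{x'}(x) f(\Psi_{x', r}(y_{x_0}))$ over $(x, x') \in \fX^2$ is tiny.
\end{proposition}

\begin{proof}
We may assume that $u_{x'} = u_0 \cdots u_m$ as above, and that $u_0(r) = 0$ unless the assumption holds at $r$. One application of Cauchy--Schwarz for each of $x_1, \dots, x_m$ removes $u_1, \dots, u_m$. This bounds the $2^m$-th power of our mean by a constant times the mean, over $x'$, $r$ and a second copy $r''$, of
\[
|u_0(r)| \cdot \Big| \frac{1}{|\fX_0|} \sum_{q \in \fX_0} f^\square(\Phi(y_q)) \Big|.
\]
Here $\Phi: F \to H^{2^m}$ collects the labellings at the vertices of the cube spanned by $r$ and $r''$, and $f^\square$ is a product of copies of $f$ and $\overline{f}$.

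Each vertex other than $r$ omits some $x_i$, so its labelling kills the given commutator. Hence right translation by the image of the commutator multiplies $f^\square$ by $\lambda$ or $\overline{\lambda}$. It follows that $f^\square$ is orthogonal, on $\Phi(F)$, to every character with $\Phi(\sigma_{x_1})$ in its kernel. So each $\chi$ that contributes in Lemma \ref{lRandom} is ramified at $x_1$, and its field has $\ff \geq Y$. By regularity, outside a tiny proportion of cases none of these fields is bad. Now (\ref{eCheb}) finishes the proof.
\end{proof}

\section{Counting from above}
\label{sUpper}
Let $K/k$ be a finite Galois extension, unramified outside $S_0$, with $K_0 \subseteq K \subseteq K_0(p)$. Let $E$ be an extension of $\Gal(K/k)$ by a finite $p$-group $P$.

\begin{proposition}
\label{pUpper}
Let $\cC \subseteq (P - \{1\}) \times E$ be stable under conjugation and fix $B \geq 0$. Consider the surjections $\varphi: G_k \to E$ over $\Gal(K/k)$ whose support has norm at most $X$, and for which $(\varphi(\sigma_q), \varphi(y_q)) \in \cC$ for all but $B$ large primes $q$ in the support. Their number is
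\[
\ll X (\log X)^{|\cC|/|E| - 1 + C\delta},
\]
where $C$ does not depend on $B$ or $\delta$.
\end{proposition}

\begin{proof}
There are $O(|P|^{\omega(\fa)})$ labellings with support $\fa$. So we may discard the $\varphi$ whose support has more than $(\log \log X)^2$ primes. By (\ref{eGood}) and Cauchy--Schwarz we may also discard those whose support is not $(\log X)^A$-good, where $A$ is large.

Let $a \geq 1$ bound the nilpotency class of $P$. Call a conjugacy class of $E$ frequent if it contains the labels of at least $a$ large primes in the support. Let $N$ be the subgroup generated by the frequent classes. For each frequent class pick $a$ such primes and call them \emph{auxiliary}. Let $\fm$ be the product of the remaining primes that are not large, have an infrequent label, or violate $\cC$. Add at most $|E|$ more primes to $\fm$, so that the labels at the $\gamma_i$, at $\fm$ and at the auxiliary primes generate $E$. Call all other primes of the support \emph{free}.

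Fix $N$ and the auxiliary labels. Note that $\fm$ has $O(1)$ large prime factors, and that $\pi := \varphi \bmod N$ is supported on $\fm$. Our count is at most
\[
\sum_\varphi \ \prod_{q \text{ free}} \mathbf{1}_{\cC}(\varphi(\sigma_q), \varphi(y_q)).
\]
The sum is over all labellings of this shape such that $\fm$ is $(\log X)^A$-good and $\pi$ factors through $\Pi$. Let $\Sigma_j$ be the same sum, with each factor averaged over the coset $\varphi(y_q) N_j$. Our sum is $\Sigma_{a + 1}$. We claim that
\begin{equation}
\label{eSigma}
\Sigma_{j + 1} - \Sigma_j \ll X \cL^{-1/3}.
\end{equation}

Decompose each factor of $\Sigma_{j + 1}$ into eigenfunctions for right translation by $N_j/N_{j + 1}$. The difference in (\ref{eSigma}) collects the products in which some free prime $x_0$ carries a non-trivial character $\lambda$. Order the primes and fix all labels and characters, which costs a factor $\exp(O((\log \log X)^3))$. The character $\lambda$ is non-trivial on a $j$-fold commutator of elements of frequent classes. Let $x_1, \dots, x_j$ be distinct auxiliary primes belonging to these classes. By Lemma \ref{lBox} we may fix the other primes and let $x = (x_0, \dots, x_j)$ run through a regular box.

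Work modulo $N_{j + 1}$ and apply Lemma \ref{lPoly}. The factor $n_J$ for the full set $J$ is trivial. Hence $\varphi_x(y_q)$ has lower order for the other free primes $q$. Listing the subsets without $0$ first, we also get
\[
\varphi_x(y_{x_0}) = \varphi_{x, \{1, \dots, j\}}(y_{x_0}) \cdot n(x),
\]
where $n(x) \in N$ has lower order. The labelling $\varphi_{x, \{1, \dots, j\}}$ is surjective, so all conjugates of the auxiliary labels are available. After fixing the value of $n(x)$, Proposition \ref{pOsc} shows that the mean over the box is tiny. This proves (\ref{eSigma}).

In $\Sigma_1$, summing over the label of a free prime $q$ gives at most
\[
\mu(q) := |N|^{-1} \cdot |\{(g, g') \in \cC : g \in N, \ g'N = \pi(y_q)\}|.
\]
This is a class function of $\pi(\mathrm{Frob}_q)$ with mean at most $\beta' := |\cC|/|E|$. Since $\fm$ is good, (\ref{eCheb}) gives $\sum_{Y < \Nm q \leq X} \mu(q)/\Nm q \leq \beta' \log \log X + O(1)$. Now recall the bound
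\begin{equation}
\label{eHT}
\sum_{\Nm \fa \leq t} f(\fa) \ll \frac{t}{\log 2t} \exp\Big(\sum_{\Nm q \leq t} \frac{f(q)}{\Nm q}\Big)
\end{equation}
for multiplicative $f \geq 0$ that are supported on squarefree ideals and bounded on primes \cite[Chapter 0]{HT}. Summing over the free primes, we obtain
\[
\Sigma_1 \ll (\log X)^{\beta'} \sum_{\fa} C_1^{\omega(\fa)} \frac{X}{\Nm \fa \cdot \log(2X/\Nm \fa)}.
\]
Here $\fa$ is the product of $\fm$ and the auxiliary primes, and $C_1$ depends only on $E$. As $\fa$ has $O(1)$ large prime factors, we may give these the weight $\delta$ in place of $C_1$. Then (\ref{eHT}) bounds the total weight of the $\fa$ with $\Nm \fa \leq t$ by $O(t (\log X)^{(C_1 + 1)\delta}/\log 2t)$. Dyadic summation completes the proof.
\end{proof}

Suppose that $K$ contains $\mu_{|P|}$. By the tame relation, every pair $(\varphi(\sigma_q), \varphi(y_q))$ with $q$ in the support lies in
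\begin{equation}
\label{eC0}
\cC_0 := \{(g, g') \in (P - \{1\}) \times E : g' g g'^{-1} = g^{\cyc(g')}\}.
\end{equation}
By Burnside's lemma, $|\cC_0|/|E|$ is the number of orbits on $P - \{1\}$ for the action from the introduction. Take $K_0 = k(\mu_p)$, take $K$ to be a high layer of $k_\infty$, and let $E$ run through the possible images of $G_k$ in $G \times \Gal(K/k)$. Since $\delta$ is arbitrary, we get the upper bound in Theorem \ref{tCount}.

\section{Finding many extensions}
\label{sLower}
The next result completes the proof of Theorem \ref{tCount}.

\begin{proposition}
\label{pLower}
We have $|\cF(X)| \gg X (\log X)^{\beta - 1} (\log \log X)^{-O(1)}$.
\end{proposition}

Fix $\psi_0$ with $\beta(\psi_0) = \beta$. Let $E$ be the image of $(\psi_0, \cyc)$ in $G \times \Z_p^\times$. Choose normal subgroups $P(\psi_0) = P_0 \supset \dots \supset P_l = 1$ of $G$ with quotients of order $p$, and put $\Gamma_j := E/P_j$. Then $\Gamma_0 = \Gal(k_\infty/k)$, and $J := P_j/P_{j + 1} \cong \Z/p$ is central in $\Gamma_{j + 1}$.

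Let $\cB_j$ be the relative cohomology group $H^3(\Gamma_j, E; \mu_{p^\infty})$. Its elements are represented by pairs $(c, \kappa)$, where $c$ is a $3$-cocycle on $\Gamma_j$ and $\kappa$ is a $2$-cochain on $E$ with $d\kappa = c$. It is finite by the Hochschild--Serre spectral sequence.

Suppose that we are given $\varphi: G_k \to \Gamma_j$ over $\Gamma_0$, a finite set $S \supseteq S_0$, and lifts $\varphi_v: G_v \to E$ of $\varphi$ that are unramified for $v \notin S$. Define a character $I$ of $\cB_j$ by
\[
I(c, \kappa) := \sum_v \inv_v(\varphi_v^\ast \kappa - \kappa_0), \qquad \text{where } \kappa_0 \in C^2(G_k, \overline{k}^\times), \ d\kappa_0 = \varphi^\ast c.
\]
It does not depend on $\kappa_0$ or on the unramified lifts outside $S$. It vanishes if the $\varphi_v$ come from a global lift. We call the data a \emph{partial solution of level $j$} if $\varphi$ is onto and $I = 0$.

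\begin{lemma}
\label{lStep}
Take a partial solution of level $j < l$. Suppose that the primes in $S$ form a $(\log X)^A$-good set, and that their product $\fa$ has $\Nm \fa \ll X$ and $\omega(\fa) \ll (\log \log X)^2$. For $t \geq Y$, there are $\gg p^{-|S|} t/\log t$ primes $r$ with $t < \Nm r \leq 2t$ for which the following holds. There are a lift $\varphi': G_k \to \Gamma_{j + 1}$ of $\varphi$ and local lifts $\varphi'_v$ of $\varphi'$, unramified outside $S \cup \{r\}$, whose character $I'$ of $\cB_{j + 1}$ vanishes. The lift $\varphi'$ is ramified at $r$. For $v \in S$ the map $\varphi'_v$ is conjugate to $\varphi_v$, and equal to it with $O(1)$ exceptions.
\end{lemma}

\begin{proof}
Let $g \in P_j$ lift $1 \in J$. Let $u: \Gamma_{j + 1} \to \Z/p$ be a cochain with $u(a\gamma) = a + u(\gamma)$ for $a \in J$, so that $du$ is inflated from $\Gamma_j$. Let $\cB' \subseteq \cB_{j + 1}$ be the subgroup on which $c$ vanishes in $H^3(J, \mu_{p^\infty}) \cong \Z/p$. Since $H^2(J, \mu_{p^\infty}) = 0$, the Hochschild--Serre spectral sequence shows that each element of $\cB'$ has a representative with
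\begin{equation}
\label{eNormal}
c = \theta \cup u + c_0, \qquad \theta \in Z^2(\Gamma_j, \mu_p), \quad c_0 \in C^3(\Gamma_j, \mu_{p^\infty}).
\end{equation}
The class of $\theta$ is well-defined, and it vanishes exactly on the image of $\cB_j$. Let $\cB'' \subseteq \cB'$ be the subgroup on which $\varphi^\ast \theta = 0$ in $H^2(k, \mu_p)$.

Only finitely many cochains on $E$, its quotients and fixed cyclic groups occur in the argument, and they can be fixed in advance. Choose an open subgroup $Z \subseteq E \cap \Z_p^\times$ such that those on $E$ and its quotients factor through the quotient by $Z$, and such that $Z$ acts trivially on all their values and on $\mu_{p|G|}$. Let $L'$ be the field cut out by $\varphi \bmod Z$. We only consider primes $r \notin S$ that split completely in $L'$.

\emph{Step 1: the lift.} The local lifts and the Hasse principle give a lift $\varphi^0: G_k \to \Gamma_{j + 1}$. By (\ref{eS0}) we may take it unramified outside $S$. For $v \in S$ write $\varphi_v \bmod P_{j + 1} = \varphi^0 \chi_v$ with $\chi_v: G_v \to \Z/p$. Choose a ramified character $\chi_r: G_r \to \Z/p$, and put $\ell_r(\eta) := \inv_r(\eta \cup \chi_r)$ for unramified $\eta: G_r \to \mu_p$. We look for a global character $\chi$ that equals $\chi_v$ at each $v \in S$, equals $\chi_r$ on inertia at $r$, and is unramified elsewhere. By Poitou--Tate duality it exists if and only if
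\begin{equation}
\label{ePT}
\ell_r(a) = -\sum_{v \in S} \inv_v(a \cup \chi_v) \quad \text{for all } a \in H^1(k, \mu_p) \text{ unramified outside } S.
\end{equation}
If $a$ is trivial on $G_{L'}$, then it comes from $\Gamma_j$, and the right side is $\pm I(-a \cup du, a \cup u) = 0$. So (\ref{ePT}) is a consistent condition on the restrictions of the classes $a$ to $G_{L'}$.

When it holds, put $\varphi' := \varphi^0 \chi$ and $\varphi'_v := \varphi_v$ for $v \in S$. Modulo $Z$, the restriction of $\varphi'$ to $G_r$ is a character into $J$. It lifts to a character $\lambda: G_r \to \Z/p|G|$, and we put $\varphi'_r := g^\lambda \cdot \cyc$. Elsewhere we take unramified lifts. If $c$ has the form (\ref{eNormal}), then $\kappa$ is a cocycle on the cyclic group $\langle g \rangle$, hence a coboundary there. In particular the new lift at $r$ does not affect the image of $\cB_j$, and $I'$ vanishes on this image.

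\emph{Step 2: the subgroup $\cB''$.} Choose elements $(c_i, \kappa_i)$ of $\cB''$ whose classes $\theta_i$ form a basis for the image of $\cB''$ in $H^2(\Gamma_j, \mu_p)$. Choose cochains $\eta_i$ with $d\eta_i = \varphi^\ast \theta_i$, unramified outside $S$. Their restrictions to $G_{L'}$ are homomorphisms. These are linearly independent modulo the restrictions of the classes $a$, since a relation would make a combination of the $\theta_i$ a coboundary on $\Gamma_j$.

Let $r$ and $\tilde{r}$ both satisfy (\ref{ePT}). The two lifts differ by a character $\chi'$ that is trivial at $S$. By (\ref{eNormal}), passing from one to the other changes $\kappa_0$ by $\eta_i \cup \chi'$. This affects only the local terms at $r$ and $\tilde{r}$, and we find that $I'(c_i, \kappa_i) + \ell_r(\eta_i)$ is independent of $r$. So we can make $I'$ vanish on $\cB''$ by prescribing the $\ell_r(\eta_i)$.

Altogether we prescribe $\ell_r$ on a subgroup of $\Hom(G_{L'}, \mu_p)$ of order $O(p^{|S|})$. This is a non-empty Frobenius condition in a Galois extension of $k$ of degree $O(p^{|S|})$ that is unramified outside $S$. The group $G_k$ acts by scalars on its Galois group over $L'$, so its irreducible characters cut out fields of bounded degree. Hence (\ref{eCheb}) applies to them, and it gives the required number of $r$.

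\emph{Step 3: the subgroup $\cB'$.} For $v \in S$ we may conjugate $\varphi'_v$ by $g$, since $J$ is central. By the usual homotopy for conjugation, this changes $I'(c, \kappa)$, up to sign, by the invariant at $v$ of
\[
(\sigma, \tau) \mapsto c(g, \sigma, \tau) - c(\sigma, g, \tau) + c(\sigma, \tau, g).
\]
For $c$ as in (\ref{eNormal}) this cocycle is $\theta$. By the Hasse principle, the characters $\inv_v \varphi^\ast \theta$ with $v \in S$ generate the dual of $\cB'/\cB''$. So $O(1)$ such moves make $I'$ vanish on $\cB'$.

\emph{Step 4: the whole group.} We may also replace $\lambda$ by $\lambda + p\lambda'$ with $\lambda'$ unramified. Up to a coboundary, the restriction of $c$ to $J$ is $\zeta \otimes (u \cup \partial u)$, where $\zeta \in \mu_p$ and $\partial$ is the Bockstein map. On $\Z/p|G|$ we have $\partial u = \pm d\xi$ with $\xi(n) = \lfloor n/p \rfloor$. So there $\kappa$ equals $\pm \zeta \otimes (u \cup \xi)$, up to a coboundary and a cochain inflated from $J$. Our move therefore changes $I'(c, \kappa)$ by $\pm \inv_r(\zeta \otimes (\chi_r \cup \lambda'))$. As $\lambda'$ varies, this gives every character of $\cB_{j + 1}/\cB'$, and we can arrange that $I' = 0$.
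\end{proof}

\begin{proof}[Proof of Proposition \ref{pLower}]
Start with the restrictions of $(\psi_0, \cyc)$ as local lifts at level $0$. Replacing the lift at a prime $q$ changes $I$ by an element of the finite dual of $\cB_0$. Let $\Lambda$ be the group generated by the elements that arise for infinitely many $q$. Fix a finite set $S_1 \supseteq S_0$ that contains
\begin{itemize}
\item the primes ramified in $\psi_0$, and those where an element outside $\Lambda$ arises;
\item primes whose Frobenius elements meet every conjugacy class of the Frattini quotient of $E$;
\item enough further primes that changing the lifts there produces any element of $\Lambda$.
\end{itemize}
We never alter the lifts at the primes of the second kind, except by conjugation. This forces all our homomorphisms to be onto.

Put $\vartheta := 1/(4l)$. Take any squarefree $\fn$ prime to $S_1$ with $\Nm \fn \leq X^\vartheta$, and any ramified lifts $\varphi_q$ at the $q \mid \fn$. After a correction at $S_1$ we get a partial solution of level $0$. The number of ramified lifts at $q$, divided by $|P_0| = p^l$, depends only on a Frobenius element in a fixed field. Its mean is $\beta$ by (\ref{eC0}). Hence
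\[
\sum_{\fn, (\varphi_q)} \frac{p^{-l \omega(\fn)}}{\Nm \fn} \gg (\log X)^\beta,
\]
and this remains true if we require that $\omega(\fn) \leq (\log \log X)^2$.

Now apply Lemma \ref{lStep} with primes $r_1, \dots, r_{l - 1}$ of norm in $(X^\vartheta, X^{2\vartheta}]$. Give a partial solution of level $j$ the weight $p^{-(l - j)\omega(\fn)}/\Nm(\fn r_1 \cdots r_j)$. By (\ref{eGood}) and Cauchy--Schwarz, those that are not $(\log X)^A$-good have total weight $O(1)$ for large $A$. So the total weight stays $\gg (\log X)^\beta$ at each level. In the last step take $\Nm r_l \asymp X/\Nm(\fn r_1 \cdots r_{l - 1})$. This produces $\gg X (\log X)^{\beta - 1}$ elements of $\cF(X)$, counted with multiplicity. Each of them determines $\fn$, the set of the $r_i$, and all but $O(1)$ of the $\varphi_q$. So the multiplicity is $(\log \log X)^{O(1)}$.
\end{proof}

\section{Selmer cocycles}
\label{sSelmer}
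Let $V$ be as in Theorem \ref{tMain}. Let $k_V$ be the field cut out by $V \oplus \Q_p(1)$. Take $K_0 \subseteq k_V$ such that $k_V/K_0$ is pro-$p$, and let $S_0$ contain the places where $V$ ramifies. As $\Gal(k_V/k)$ is finitely generated, there are finitely many possibilities for the image
\[
\cG \subseteq G \times \Gal(k_V/k)
\]
of $G_k$, so we may fix it. Put $P := \cG \cap G \subseteq P(\psi)$. By Propositions \ref{pUpper} and \ref{pLower}, we may assume that $P - \{1\}$ has $\beta$ orbits, since otherwise these $\psi$ have density zero. This forces $P = P(\psi)$. From now on $\psi$ runs through the elements of $\cF(X)$ with image $\cG$. The words \emph{almost all} allow $o(|\cF(X)|)$ exceptions. We write $\Omega_\psi := \ker(G_k \to \cG)$.

Fix an irreducible $\rho$ that is non-trivial on $P$, and put $P_\rho := P \cap \ker \rho$. The normal subgroup $\rho(P)$ meets the center of $\rho(G)$. So we may fix $z \in P$ such that $\rho(z)$ is a scalar of order $p$.

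We realize $V$ and $\rho$ over a large finite extension of $\Q_p$. The letter $\VV$ always denotes a semisimple $\Q_p[\cG]$-module whose constituents occur in $V \otimes \rho$ or $(V \otimes \rho)^\vee$. The group $P_\rho$ acts trivially on $\VV$. The action of $z$ commutes with $\cG$ and makes $\VV$ a vector space over $\Q_p(\zeta_p)$, with uniformizer $\varpi := z - 1$. We call a cocycle $G_v \to \VV$ \emph{finite} if its class lies in $H^1_f$. Finite cocycles are orthogonal under every equivariant pairing into $\Q_p(1)$, by \cite[Proposition 3.8]{BK}.

\begin{mydef}
A \emph{frame} in $\VV$ is a pair $(T, c)$, where $T$ is a $\cG$-stable lattice and $c \in Z^1(\cG, \VV/T)$. Given $\psi$, let $Z_n(T, c)$ be the set of cocycles $w: G_k \to \VV/\varpi^n T$ with $w \equiv c \bmod T$ whose restriction to each $G_v$ is the reduction of a finite cocycle. Let $Z_{n, j}(T, c)$ be its image modulo $\varpi^j T$. We omit $c$ if it is zero. We call $w$ \emph{full} if $w(\Omega_\psi)$ surjects onto $T/\varpi T$.
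\end{mydef}

The set $Z_n(T, c)$ is empty or a coset of $Z_n(T)$. The fibers of $Z_n(T, c) \to Z_{n, j}(T, c)$ are cosets of $\varpi^j Z_{n - j}(T)$. In particular
\begin{equation}
\label{eFibers}
|Z_{n, 1}(T)| = \frac{|Z_n(T)|}{|Z_{n - 1}(T)|}, \qquad |Z_{n, j}(T)| \leq |Z_{n - j + 1, 1}(T)|^j.
\end{equation}
An element of $Z_n(T, c)$ vanishes on inertia at the primes outside the support of $\psi$.

Each argument below involves finitely many frames. For each of them choose a stable lattice $T_1 \supseteq T$ with $c(\cG) \subseteq T_1/T$. Then fix an open normal subgroup $\cN$ of $\cG$, contained in $\Gal(k_V/K_0)$, such that each $c$ vanishes on $\cN$ and $\cN$ acts trivially on $\mu_{p^2|G|}$ and on each $|G|^{-1} T_1/\varpi T$.

Call a prime $q$ \emph{special} for $\psi$ if it is large and the image of $(\sigma_q, y_q)$ in $\cG/\cN$ is conjugate to $(z, 1)$. The \emph{values} of $w$ at $q$ are the elements $w(\sigma) \bmod \varpi T$, where $\sigma$ runs through the conjugates of $\sigma_q$ with image $z$. Call $w$ \emph{$B$-rich} if each lift of $c(z)$ to $\VV/\varpi T$ is a value of $w$ at $B$ or more special primes.

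\begin{lemma}
\label{lRich}
Let $\delta$ be small in terms of the frames and $\cN$, and fix $B$. For almost all $\psi$, every full element of $Z_1(T, c)$ is $B$-rich.
\end{lemma}

\begin{proof}
A full $w$ gives a surjection, with the same support as $\psi$, from $G_k$ onto
\[
E := \{(t, \gamma) \in (T_1/\varpi T) \rtimes (\cG/\cN) : t \equiv c(\gamma) \bmod T\}.
\]
Suppose that $(\sigma_q, y_q)$ has image $(g, g')$ in $\cG$. The finite cocycles at $q$ are those whose values at $(\sigma_q, y_q)$ have the form
\[
((g - 1)t, \ (g' - 1)t + t_0), \qquad t \in (g - 1)\VV, \quad t_0 \in \VV^g.
\]
These pairs form a $\Q_p(\zeta_p)$-space of the same dimension as $\VV$. So those congruent to $(c(g), c(g'))$ have at most $|T/\varpi T|$ reductions modulo $\varpi T$. They have $t \in |G|^{-1} T_1$, so the set of reductions depends only on $(g, g') \bmod \cN$.

Let $(g, g')$ run through the set $\cC_0$ of (\ref{eC0}) for $\cG/\cN$. We obtain a conjugation-stable set $\cC$ of pairs in $E$ with $|\cC| \leq \beta |E|$, which contains the pair at every prime of the support. It also contains $((a, z), 1)$ for each lift $a$ of $c(z)$. Remove the conjugacy class of this pair and apply Proposition \ref{pUpper}. The number of $(\psi, w)$ that are not $B$-rich is then $O(X (\log X)^{\beta - 1 - 1/|E| + C\delta})$. This is $o(|\cF(X)|)$ by Proposition \ref{pLower}.
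\end{proof}

The same argument with $E = \cG/\cN$ shows that, for almost all $\psi$, every $g \in P$ is the image of an inertia element at some prime. Suppose that $Z_1(T, c)$ is non-empty for such a $\psi$. Finite cocycles vanish on inertia groups that act trivially, so $c$ vanishes on $P_\rho$. After changing $c$ by a coboundary, which only translates the sets $Z_n$, we have $c(z) = 0$. As $z$ is central modulo $P_\rho$, comparing $c(z\gamma)$ with $c(\gamma z)$ then gives $\varpi c = 0$. We call a frame \emph{normalized} if
\[
\varpi c = 0 \quad \text{and} \quad c(\langle z \rangle P_\rho) = 0.
\]
It therefore suffices to treat normalized frames. For a given $T$ there are finitely many.

\section{The self-pairing}
\label{sPairing}
Fix a normalized frame $(T, c)$ and put $U := \varpi^{-1} T$. Fix $n \geq 4$ that is at least the nilpotency class of $G$. Let $b: \VV \times \VV \to \Q_p(1)$ be an equivariant $\Q_p$-bilinear form, and let $s := b + b^t$, where $b^t$ is the transpose. We regard both as forms with values in $\Q_p(1)/\Z_p(1) = \mu_{p^\infty}$, and we assume that
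\begin{equation}
\label{eForms}
s(\varpi^{n + 1} T, T) = 0, \qquad b(\varpi^{n + 2} T, T) = 0.
\end{equation}
Note that the adjoint of $\varpi$ is a unit times $\varpi$.

Given $w \in Z_n(T, c)$, choose a cochain $\tilde{w}: G_k \to U$ lifting $w$, and choose finite local cocycles $w_v$ lifting $w$, unramified where $\psi$ is. Define
\begin{equation}
\label{ePairing}
\langle w \rangle := \sum_v \inv_v \big((\tilde{w} - w_v) \cup_b \tilde{w} - \kappa\big), \qquad \text{where } \kappa \in C^2(G_k, \overline{k}^\times), \ d\kappa = d\tilde{w} \cup_b \tilde{w}.
\end{equation}
This is independent of $\kappa$ by reciprocity, and of the $w_v$ by orthogonality. If $\tilde{w}$ changes by $f$, then we may change $\kappa$ by $f \cup_b \tilde{w}$, so it is also independent of $\tilde{w}$.

\begin{lemma}
\label{lVanish}
If $w \bmod \varpi^2 T$ lies in $Z_{n + 3, 2}(T, c)$, then $\langle w \rangle = 0$.
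\end{lemma}

\begin{proof}
Let $w' \in Z_{n + 3}(T, c)$ agree with $w$ modulo $\varpi^2 T$. By (\ref{eForms}) we may replace the second factor $\tilde{w}$ in (\ref{ePairing}) by $\tilde{w}'$ and take $\kappa = \tilde{w} \cup_b \tilde{w}'$. The local terms become $-w_v \cup_b w'_v$, whose invariants vanish.
\end{proof}

Call $w$ \emph{non-degenerate} if $\psi$ has at least $n + 2$ special primes, and $w$ has values $a_1, \dots, a_4$ at four distinct special primes with
\begin{equation}
\label{eNondeg}
s(\varpi^n(a_1 - a_2), a_3 - a_4) \neq 0.
\end{equation}

List the support of $\psi$ in some order. A cocycle is then recorded by the vector of its values at the $\gamma_i$ and at the $\sigma_q$ with $q$ in the support. The \emph{profile} of $\psi$ consists of the vector of labels of $\psi$, the positions of the special primes, and the sets $Z_1(T, c), \dots, Z_n(T, c)$ regarded as sets of vectors. A \emph{weight} is a function $\alpha(\psi, w)$ with $|\alpha| \leq 1$ that is determined, for any ordering, by the profile and the vector of $w$. The indicator functions of richness and of non-degeneracy are weights.

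\begin{proposition}
\label{pKey}
For every weight $\alpha$ we have
\[
\sum_\psi \ \sum_{\substack{w \in Z_n(T, c) \\ \textup{non-degenerate}}} \alpha(\psi, w) \, e(\langle w \rangle) = o(|\cF(X)|).
\]
\end{proposition}

\subsection{A lemma in group cohomology}
We first show that the class of $d\tilde{w} \cup_b \tilde{w}$ depends naturally on $b + b^t$. For $p = 2$ this needs extra structure.

Let a finite group $\Gamma$ act on finite abelian $p$-groups $M$ and $C$, and let $M_0 \subseteq M$ be a submodule. Put $Q := (M/M_0) \rtimes \Gamma$, and let $\tilde{w}: Q \to M$ lift the tautological cocycle. By a \emph{form} we mean an equivariant pairing $M \times M \to C$ that vanishes on $M_0 \times M_0$. A form $b$ gives a class $[b] := [d\tilde{w} \cup_b \tilde{w}] \in H^3(Q, C)$.

If $p = 2$, assume that we are also given a homomorphism $\Gamma \to \Z/2$ and a grading $M = M^+ \oplus M^-$ for which $M_0$ is graded. We require that even elements of $\Gamma$ preserve the summands, that odd elements exchange them, and that forms vanish on $M^+ \times M^+$ and $M^- \times M^-$.

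\begin{lemma}
\label{lEvens}
To each symmetric form $s$ one can attach a class $\{s\} \in H^3(Q, C)$, natural in all the data, with $\{0\} = 0$ and the following properties.
\begin{enumerate}
\item[(a)] If $p$ is odd or $\Gamma \to \Z/2$ is onto, then $\{b + b^t\} = [b]$ for every form $b$.
\item[(b)] If $p$ is odd or $\Gamma \to \Z/2$ is trivial, then $\{s\} = [a]$ for some form $a$ with $a + a^t = s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the bar resolution of $Q$, and let $\mathcal{K}$ be the complex $M_0 \to M$ in degrees $-2, -1$. The pair $(d\tilde{w}, \tilde{w})$ is a chain map $\mathcal{P} \to \mathcal{K}$. Let $\mathcal{D}$ be the complex $C \oplus C \to C$, $(t, t') \mapsto t - t'$, in degrees $-3, -2$. It is quasi-isomorphic to the diagonal copy of $C[3]$. Applying a form $b$ to $M_0 \otimes M$, $M \otimes M_0$ and $M \otimes M$ gives a chain map $\mathcal{K} \otimes \mathcal{K} \to \mathcal{D}$. The composite $\mathcal{P} \otimes \mathcal{P} \to \mathcal{D}$ represents $[b]$.

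Exchanging the tensor factors, with the usual signs, turns $b$ into $b^t$. The matching involution $\iota$ of $\mathcal{D}$ exchanges the two copies of $C$ in degree $-3$ and is $-1$ in degree $-2$. It fixes the diagonal, so $[b] = [b^t]$. For odd $p$ we may therefore put $\{s\} := [s/2]$.

Let $p = 2$. Project to $\mathcal{K}^+ \otimes \mathcal{K}^-$, and twist the actions of $Q$: odd elements now also exchange the tensor factors, and they also act by $\iota$ on $\mathcal{D}$. Then $\mathcal{P} \otimes \mathcal{P}$ is still a resolution of $\Z$, and $\mathcal{D}$ is still quasi-isomorphic to $C[3]$. For symmetric $s$ the maps
\[
\mathcal{P} \otimes \mathcal{P} \to \mathcal{K}^+ \otimes \mathcal{K}^- \xrightarrow{\ s\ } \mathcal{D}
\]
are equivariant for the twisted actions. They define a morphism $\Z \to C[3]$ in the derived category, which is our class $\{s\}$. Part (b) holds with $a(t, t') := s(t^+, t'^-)$.

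For (a), the map $\mathcal{K}^+ \otimes \mathcal{K}^- \to \mathcal{D}$ given by $b$ is equivariant for the even subgroup of $Q$. Its conjugate under an odd element is the map given by $b^t$. By the projection formula, $\{b + b^t\}$ is the corestriction of $[b']$, where $b'(t, t') := b(t^+, t'^-)$. But $b$ is the sum of $b'$ and its conjugate, so this corestriction is also $[b]$.
\end{proof}

\subsection{Proof of Proposition \ref{pKey}}
Put $m := n + 1$, so that $\varpi^n T = \varpi^m U$. By (\ref{eForms}) we have
\begin{equation}
\label{eFormsU}
s(\varpi^{m + 2} U, U) = 0, \qquad b(\varpi^{m + 3} U, U) = 0.
\end{equation}

\emph{Step 1: reduction to a box.} The $\psi$ whose support has more than $(\log \log X)^2$ primes are negligible. For the others we average over the orderings of the support. We then fix the profile, the vector of $w$, and the set of ramified places in $S_0$. There are $\exp(O((\log \log X)^4))$ choices. Number $m + 1$ special positions from $0$ to $m$, in such a way that the element $a_i$ of (\ref{eNondeg}) is a value at position $i$. Write $x_0, \dots, x_m$ for the primes in these positions and $\fm$ for the product of the others. Let $\cA$ be the set of $x$ for which the labels define a homomorphism $\psi$ with the given data. By Lemma \ref{lBox}, it suffices to show that $\mathbf{1}_{\cA} \cdot e(\langle w \rangle)$ has tiny mean on a regular box.

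Let $E$ be the quotient of $U \rtimes \cG$ by $\varpi^{m + 1} U$ and a small open subgroup of $\cN$. Let $N$ be the image of $T \rtimes \langle z \rangle P_\rho$. It is normal in $E$, and $N_m$ lies in $\varpi^m U/\varpi^{m + 1} U$, which is central in $N$. Take any vector with entries in $U$ whose entries at the positions $0, \dots, m$ lie in $T$. Together with the labels of $\psi$ it defines labellings $\varphi_x: F \to E$. By Lemma \ref{lPoly}, the following have lower order:
\begin{enumerate}
\item[(i)] the values of $\varphi_x$ at the local generators for $S_0$ and $\fm$, and at the further relators of Lemma \ref{lRel};
\item[(ii)] the elements $\varphi_x(y_{x_i}) \bmod \varpi^m U$;
\item[(iii)] the values of $\varphi_x$ at the tame relators of the $x_i$, which are determined by (ii) and $x_i$.
\end{enumerate}
Here and below, an additional dependence on a single $x_i$ is harmless. Indeed, the rule by which $x_i$ turns boundedly many values into boundedly many others is itself a statistic.

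The $U$-component of $\varphi_x$ is additive in the vector. So $O((\log \log X)^4)$ statistics, each with boundedly many values, give (i)--(iii) for all vectors at once. They decide whether $\psi$ factors through $\Pi$, where it ramifies, which primes are special, and which vectors lie in $Z_1, \dots, Z_n$. Hence $\mathbf{1}_{\cA}$ has lower order. Now fix a lift to $U$ of the vector of $w$, and write $w_x: F \to U$ for the resulting cocycle. After subdividing $\cA$, we may assume that (i)--(iii) are constant on $\cA$ for this vector.

\emph{Step 2: passing to cubes.} For $x, x' \in \fX$ and $\varepsilon \in \{0, 1\}^{m + 1}$, let $x^\varepsilon$ have coordinate $x_i$ if $\varepsilon_i = 1$ and $x'_i$ otherwise. Apply Cauchy--Schwarz to duplicate $x_m$. Split the resulting sum into boundedly many pieces according to
\begin{enumerate}
\item[(iv)] the images in $E$ of $y_{x_m}$ and $y_{x'_m}$ under the two labellings that omit position $0$ and have $x_m$, respectively $x'_m$, in position $m$.
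\end{enumerate}
In each piece, apply Cauchy--Schwarz to duplicate $x_0, \dots, x_{m - 1}$. Call $(x, x')$ \emph{admissible} if all $x^\varepsilon$ lie in $\cA$ and (iv) has the given value on all edges in direction $m$. For fixed $x'$, admissibility is a condition of lower order on $x$. This is because $\mathbf{1}_{\cA}$ has lower order, every vertex other than $x$ omits a coordinate of $x$, and (iv) does not involve $x_0$. It remains to show that
\begin{equation}
\label{eCube}
\mathbf{1}_{(x, x') \text{ admissible}} \cdot e\Big(\sum_\varepsilon (-1)^{|\varepsilon|} \langle w_{x^\varepsilon} \rangle\Big)
\end{equation}
has tiny mean on $\fX^2$.

Fix an admissible pair. Let $\chi_i: F \to \Z/p$ send $\sigma_{x_i}$ to $1$, $\sigma_{x'_i}$ to $-1$, and the other generators to $0$. The action on $U$ at $x^\varepsilon$ is the action at $x'$ multiplied by $z^{\sum \varepsilon_i \chi_i}$. In particular each $\chi_i$ factors through $\Pi$.

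On functions $\{0, 1\}^{m + 1} \to U$, let $e_i$ be multiplication by $\varpi \varepsilon_i$. Then $e_i^2 = \varpi e_i$, and $\tau_i := 1 + e_i$ is multiplication by $z^{\varepsilon_i}$. Put
\[
e_I := \prod_{i \in I} e_i, \qquad M := \bigoplus_{I \subseteq \{0, \dots, m\}} e_I U.
\]
The group $F$ acts on $M$ by its action at $x'$ times $\prod \tau_i^{\chi_i}$. The cocycle $\mathbf{w} := (w_{x^\varepsilon})_\varepsilon$ takes values in $M$. To see this, check it on the generators, using that the entries at the positions $0, \dots, m$ lie in $\varpi U$. Write $\mathbf{w}(y) = \sum_I e_I t_I(y)$. M\"obius inversion gives
\begin{equation}
\label{eMob}
\varpi^{|I|} t_I(y) = \sum_{\varepsilon \subseteq I} (-1)^{|I| - |\varepsilon|} w_{x^\varepsilon}(y).
\end{equation}
So, for fixed $x'$, the coefficient $t_I(y)$ depends only on $y$ and $(x_i)_{i \in I}$.

Put $M_0 := \varpi M + e_0 M$. Let $M_1 \subseteq M_0$ consist of the functions with values in $\varpi^m U$. By (\ref{eMob}), an element of $M/M_1$ is given by
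\begin{equation}
\label{eCoords}
t_I \bmod \varpi^{m - |I|} \ \text{ for } |I| < m, \qquad \text{and} \qquad t_{\{1, \dots, m\}} \bmod \varpi.
\end{equation}
The cocycle $\mathbf{w}$ sends each relator into $M_1$. Indeed, its values lie in $\varpi^m U$, and by (i) and (iii) they depend modulo $\varpi^{m + 1} U$ on at most one $\varepsilon_i$. By Lemma \ref{lRel} we get a homomorphism
\[
\Phi: G_k \to (M/M_1) \rtimes (\Gamma \times \langle \tau_0, \dots, \tau_m \rangle).
\]
Here $\Gamma$ is a finite quotient of $\cG$ that acts on $U/\varpi^{2m} U$ and on the values of $b$. We work modulo $\varpi^{2m} M$ from now on.

\emph{Step 3: the cohomology class.} Define $\Delta b(t, t') := \sum_\varepsilon (-1)^{|\varepsilon|} b(t(\varepsilon), t'(\varepsilon))$ on $M$, and define $\Delta s$ likewise. In (\ref{ePairing}), use the lifts $\tilde{w}_\varepsilon$ that come from a section $M/M_1 \to M$. The alternating sum of the cocycles $d\tilde{w}_\varepsilon \cup_b \tilde{w}_\varepsilon$ is then the pullback under $\Phi$ of the cocycle defining $[\Delta b]$.

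By (\ref{eFormsU}), for $t, t' \in U$ we have
\begin{equation}
\label{eDs}
\Delta s(e_I t, e_J t') =
\begin{cases}
\pm s(\varpi^{|I|} t, \varpi^{|J|} t') & \text{if } I \text{ and } J \text{ partition } \{0, \dots, m\}, \\
0 & \text{otherwise.}
\end{cases}
\end{equation}
Thus $\Delta s$ factors through $M/\varpi M$, has values in $\mu_p$, and vanishes on $M_0 \times M_0$. Put
\[
M_2 := M_0 \cap (\varpi, e_0, \dots, e_{m - 1})^{m - 1} M.
\]
This contains $M_1$, and $\Delta b$ vanishes on $M_2 \times M_2$ because $2m - 2 \geq m + 3$.

If $p = 2$, then $M = U \otimes \Z_2[\langle \tau_0, \dots, \tau_m \rangle]$, and we grade it by the exponent of $\tau_m$. The submodules $M_0$, $M_2$ and $\varpi M$ are graded. The form $\Delta b$ vanishes on pairs of equal degree, since the values of $b$ in its definition are then independent of $\varepsilon_m$.

For every $p$ we may now apply Lemma \ref{lEvens}(a) to $(M, M_2)$ and then use naturality. It follows that $[\Delta b]$ is inflated from the class $\{\Delta s\}$ of the pair $(M/\varpi M, M_0/\varpi M)$. Write $\overline{M} := M/M_0$, so that $M/\varpi M = \overline{M} \oplus e_0 \overline{M}$. Let $\overline{\Gamma}$ be the image of $\Gamma$ in $\mathrm{Aut}(U/\varpi U) \times \mathrm{Aut}(\mu_p)$. Since $\tau_0$ acts trivially on $\overline{M}$, our class lives on a direct product:
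\[
\{\Delta s\} \in H^3(H_0 \times \langle \tau_0 \rangle, \mu_p), \qquad H_0 := \overline{M} \rtimes (\overline{\Gamma} \times \langle \tau_1, \dots, \tau_m \rangle).
\]
It vanishes on $H_0$, by naturality applied to the pair $(\overline{M}, 0)$, on which $\Delta s$ is zero. The K\"unneth formula now gives
\begin{equation}
\label{eKunneth}
\{\Delta s\} = \chi_0 \cup \theta + \partial \chi_0 \cup \theta', \qquad \theta \in H^2(H_0, \mu_p), \quad \theta' \in H^1(H_0 \times \langle \tau_0 \rangle, \mu_p).
\end{equation}
Let $H$ be the extension of $H_0$ by $\mu_p$ defined by $\theta$. We need two properties of $\theta$.

First, let $M' \subseteq \overline{M}$ be stable under a subgroup $\Gamma'$ of $\overline{\Gamma} \times \langle \tau_1, \dots, \tau_m \rangle$, and graded if $p = 2$. By naturality,
\begin{equation}
\label{eIsotropic}
\text{if } \Delta s \text{ vanishes on } M' \oplus e_0 M', \text{ then } \theta \text{ vanishes on } M' \rtimes \Gamma'.
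\end{equation}

Second, restrict to $\overline{M} \times \langle \tau_0 \rangle$. There $\{\Delta s\} = [a]$ with $a + a^t = \Delta s$, by Lemma \ref{lEvens}(b). The obvious lift satisfies $d\tilde{w} = \chi_0 \cup e_0 \tilde{w}$, so $\theta$ restricts to the cocycle $(t, t') \mapsto a(e_0 t, t')$ on $\overline{M}$. Invariance under $\tau_0$ gives $a(e_0 t', t) = -a(t', e_0 t)$. Hence
\begin{equation}
\label{eComm}
\text{lifts to } H \text{ of } t, t' \in \overline{M} \text{ have commutator } \pm \Delta s(e_0 t, t').
\end{equation}

\emph{Step 4: the governing field.} Let $\Psi_0: G_k \to H_0$ be induced by $\Phi$. It does not depend on $x_0$. Position $0$ may even be omitted in computing it, since the label there is trivial modulo $\varpi$. We claim that $\Psi_0^\ast \theta$ vanishes at every place $v$.
\begin{itemize}
\item Let $v \in S_0$, $v \mid \fm$ or $v \in \{x_m, x'_m\}$. By (i) and (iv), the images in $E$ of the local generators do not depend on $\varepsilon_1$. So $\chi_1$ vanishes on $G_v$, and by (\ref{eMob}) so does $t_I \bmod \varpi$ for $1 \in I \subseteq \{1, \dots, m\}$. Apply (\ref{eIsotropic}) with $M'$ the image of $\sum_{1 \notin I} e_I U$.
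\item Let $v \in \{x_i, x'_i\}$ with $1 \leq i < m$. Consider the vertices that contain $v$. There $w_{x^\varepsilon}(y_v)$ is constant modulo $\varpi^m U$ by (ii), and it lies in $\varpi U$ since $v$ is special. So $t_I(y_v) \equiv 0 \bmod \varpi$ for all $I \subseteq \{1, \dots, m\} - \{i\}$, and the same holds for $\sigma_v$. Apply (\ref{eIsotropic}) with $M' = e_i \overline{M}$.
\item At all other places $\Psi_0$ is unramified.
\end{itemize}
This proves the claim. Hence $\Psi_0^\ast \theta = d\eta$ for a cochain $\eta$, which gives a lift $\Psi: G_k \to H$ of $\Psi_0$. By (\ref{eS0}) we may choose it to be supported on the primes in $\fm, x', x_1, \dots, x_m$. We also choose it independently of $x_0$.

Let $h_i \in H_0$ be the image of a conjugate of $\sigma_{x_i}$. It has the form $(e_i a'_i, \tau_i)$. The value of $w$ at a conjugate depends only on the image in $\cG$ of the conjugating element. So for $i \leq 4$ we can choose the conjugates such that $a'_i \equiv \varpi^{-1} a_i$ modulo $(e_1, \dots, e_m)\overline{M}$. In $H_0$ we have
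\[
[h_i, h_j] = \pm e_i e_j (a'_i - a'_j), \qquad [h_i, t] = \pm e_i t \quad (t \in \overline{M}).
\]
By (\ref{eComm}), (\ref{eDs}) and (\ref{eNondeg}), the corresponding commutator
\[
\big[[h_m, \dots, [h_5, [h_1, h_2]] \dots], \ [h_3, h_4]\big],
\]
formed in $H$, is a non-trivial element of $\mu_p$.

\emph{Step 5: conclusion.} The character $\chi_0$ is trivial at $S_0$ by (i). It ramifies only at $x_0$ and $x'_0$, whose norms are $1$ modulo $p^2$. So $\partial \chi_0$ is everywhere locally trivial, and $\partial \chi_0 = d\xi$ for some cochain $\xi$. We choose $\xi$ to depend only on $(x_0, x'_0)$ and to be unramified outside $S_0 \cup \{x_0, x'_0\}$. By (\ref{eKunneth}), there is a fixed $2$-cochain $\nu$ on the target of $\Phi$ such that the alternating sum in (\ref{eCube}) equals
\[
\sum_v \inv_v \Big( \sum_\varepsilon (-1)^{|\varepsilon|} (\tilde{w}_\varepsilon - w_{\varepsilon, v}) \cup_b \tilde{w}_\varepsilon + \chi_0 \cup \eta - \xi \cup \Phi^\ast \theta' - \Phi^\ast \nu \Big).
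\]
Fix $x'$. Only the places in $S_0$, $\fm$, $x$ and $x'$ contribute. The term at $v$ is determined by $v$ and the values of $\Phi$, $\Psi$ and $\xi$ at the local generators.

For $v \neq x_0$, all these values have lower order. Indeed, $\Psi$ and $t_{\{1, \dots, m\}}$ do not involve $x_0$. Each of the other coordinates in (\ref{eCoords}) involves at most $m$ of the $x_i$, even when $v$ is counted, and so do $\xi$ and the $\chi_i$.

For $v = x_0$ the same applies to everything except $\Psi(y_{x_0})$, which determines the last coordinate in (\ref{eCoords}). Multiplying $\Psi(y_{x_0})$ by an element of $\mu_p$ changes $\eta$ on $G_v$ by an unramified character. Since $\chi_0$ is ramified at $x_0$, this changes the local term by an injective character of $\mu_p$.

We conclude that (\ref{eCube}) is a sum of boundedly many terms $u_{x'}(x) f(\Psi(y_{x_0}))$. Here $u_{x'}$ has lower order, and $f: H \to \mathbb{C}$ transforms under $\mu_p$ by a non-trivial character. By Step 4, Proposition \ref{pOsc} applies to each term, and the proof is complete. \qed

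\section{Proof of the main theorems}
\label{sProofs}
Call a function of $\psi$ \emph{tight} if the upper density of the $\psi$ where it exceeds $C$ tends to $0$ as $C \to \infty$. The size of $Z_1(T)$ need not be tight, but this is repaired at higher levels.

\begin{proposition}
\label{pTight}
For every $\VV$, every stable lattice $T$ and every $j$, there is an $n$ such that $|Z_{n, j}(T)|$ is tight.
\end{proposition}

\begin{proof}
There are lattices $T_i$ in irreducible modules with $\varpi^a \bigoplus T_i \subseteq T \subseteq \bigoplus T_i$ for some $a$. Then $|Z_{n, j}(T)| \leq \prod_i |Z_{n, j + a}(T_i)|$. By (\ref{eFibers}), we may therefore assume that $\VV$ is irreducible and $j = 1$.

By irreducibility, there is an $a$ such that every stable lattice $T' \subseteq T$ with $T' \not\subseteq \varpi T$ contains $\varpi^a T$. Let $n > a$ and $w \in Z_n(T)$, and let $T'$ be the preimage of $w(\Omega_\psi)$ in $T$. We obtain the following dichotomy.
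\begin{enumerate}
\item[($\ast$)] Either $w \bmod \varpi$ lies in the finite group $Z^1(\cG, T/\varpi T)$, or $w$ reduces to a full element of $Z_{n - a}(T', c')$ for one of finitely many frames $(T', c')$ with $T' \subseteq T$ and $T' \not\subseteq \varpi T$.
\end{enumerate}
So it suffices to prove the following for a normalized frame $(T, c)$ and large $n$: the number of full elements of $Z_{n + 1, 1}(T, c)$ has bounded average, after removing a density zero set of $\psi$.

Put $T^\vee := \Hom(T, \Z_p(1))$. We use the frame $(T \oplus T^\vee, (c, 0))$ and the form
\[
b((t, t'), (u, u')) := u'(\varpi^{-n - 1} t).
\]
It satisfies (\ref{eForms}), and $s(\varpi^n \cdot, \cdot)$ is a perfect pairing on $(T \oplus T^\vee)/\varpi$.

For $w \in Z_n(T, c)$, the function $w^\vee \mapsto \langle (w, w^\vee) \rangle$ is additive on $Z_n(T^\vee)$. It vanishes if $w \bmod \varpi T$ lies in $Z_{n + 1, 1}(T, c)$. To see this, write $w = w' + \varpi w''$ with $w' \in Z_{n + 1}(T, c)$ and $w'' \in Z_{n - 1}(T)$, and take $\kappa = \varpi \tilde{w}'' \cup_b \tilde{w}^\vee$. The local terms become $-\varpi w''_v \cup_b w^\vee_v$, whose invariants vanish. By Lemma \ref{lRich} with $B$ large, the number that we want to bound is therefore at most
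\begin{equation}
\label{eMoment}
\frac{1}{|Z_{n - 1}(T)| \cdot |Z_n(T^\vee)|} \sum_{\substack{w \in Z_n(T, c) \\ B\text{-rich}}} \ \sum_{w^\vee \in Z_n(T^\vee)} e(\langle (w, w^\vee) \rangle)
\end{equation}
for almost all $\psi$. Note that each inner sum is non-negative.

Fix a $B$-rich $w$, and suppose that $(w, w^\vee)$ is degenerate. Let $\cA_0$ be the set of values that this pair takes at four or more special primes. For large $B$ the set $\cA_0$ surjects onto $T/\varpi T$. Its differences span an isotropic subspace, which is therefore the graph of a linear map and equal to its own orthogonal complement. By degeneracy again, every value at a special prime lies in one coset of this graph. So the values of $w^\vee$ are one of $O(1)$ affine functions of the values of $w$.

If two cocycles $w^\vee$ give the same function, then all values of their difference vanish. By ($\ast$) for $T^\vee$ and Lemma \ref{lRich}, for almost all $\psi$ such a difference lies in $Z^1(\cG, T^\vee/\varpi T^\vee)$ modulo $\varpi$. Thus there is a constant $C_1$ such that almost all $\psi$ have this property: for each $B$-rich $w$, the $w^\vee$ with $(w, w^\vee)$ degenerate have at most $C_1$ reductions modulo $\varpi$. The property can be read off from the profile.

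Sum (\ref{eMoment}) over the $\psi$ with this property. The non-degenerate pairs contribute $o(|\cF(X)|)$ by Proposition \ref{pKey}. For each $\psi$, the degenerate pairs contribute at most
\[
C_1 \cdot |Z_{n, 1}(T)|/|Z_{n, 1}(T^\vee)|.
\]
At a prime $q$, the local conditions for $T/\varpi^i$ and $T^\vee/\varpi^i$ are exact annihilators of each other, and each has the size of the corresponding $H^0$; see \cite[Chapter 1]{Rubin}. So the Greenberg--Wiles formula gives $|Z_i(T)| \asymp |Z_i(T^\vee)|$ for fixed $i$. By (\ref{eFibers}) the last ratio is $O(1)$.
\end{proof}

\begin{proposition}
\label{pSpan}
Suppose that $\VV$ has a non-zero equivariant symmetric form $s_0$ with values in $\Q_p(1)$. Then, for almost all $\psi$, there is no class $w \in H^1_f(k, \VV)$ such that $w(\Omega_\psi)$ spans $\VV$.
\end{proposition}

\begin{proof}
Given such a class, $T := w(\Omega_\psi)$ is a stable lattice and $c := w \bmod T$ factors through $\cG$. The cocycle $w$ gives a full element of $Z_n(T, c)$ for every $n$. By the Jordan--Zassenhaus theorem, $\VV$ has finitely many stable lattices up to automorphism. So we may fix a normalized frame $(T, c)$.

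For large $j$ put $b := p^{-j} s_0/2$, and let $n$ be the largest integer with $s(\varpi^n T, T) \neq 0$ in $\mu_{p^\infty}$. Then (\ref{eForms}) holds. Choose a sequence $n_0 < n_1 < \dots$ of such integers, with gaps at least $3$ and with $n_0$ so large that Section \ref{sPairing} applies and $|Z_{n_0, 2}(T)|$ is tight.

Fix $i$ and $C$, and take $B \geq n_i + 2$. Let $R_n(\psi)$ be the number of $B$-rich elements of $Z_{n, 2}(T, c)$. It is non-increasing in $n$. For $n \in \{n_0, \dots, n_i\}$, every $B$-rich element of $Z_n(T, c)$ is non-degenerate. Lemma \ref{lVanish} gives
\[
R_{n + 3} \leq \frac{1}{|Z_{n - 2}(T)|} \sum_{\substack{w \in Z_n(T, c) \\ B\text{-rich}}} \frac{1 + \mathrm{Re} \, e(\langle w \rangle)}{2}.
\]
The condition $R_{n_0} \leq C$ can be read off from the profile, so Proposition \ref{pKey} yields
\[
\sum_{\psi : R_{n_0} \leq C} R_{n + 3} \leq \frac{1}{2} \sum_{\psi : R_{n_0} \leq C} R_n + o(|\cF(X)|).
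\]
Hence the $\psi$ with $R_{n_0} \leq C$ and $R_{n_i} \geq 1$ have upper density at most $2^{-i} C$. By Lemma \ref{lRich}, almost all $\psi$ that admit a class $w$ for our frame have $R_{n_i} \geq 1$. Since $R_{n_0} \leq |Z_{n_0, 2}(T)|$, we finish by letting $i \to \infty$ and then $C \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
There are finitely many possibilities for $\cG$, $\rho$ and the $\cG$-module $W$, so we may fix them. As $P = P(\psi)$, the hypothesis on $\rho$ says that $\rho$ is non-trivial on $P$. Let $\mathbb{K}$ be a finite extension of $\Q_p$ over which $W$ is defined. Up to isomorphism, $W \oplus W^\vee$ has finitely many $\Q_p[\cG]$-submodules. We discard the exceptions to Proposition \ref{pSpan} for all of them.

Suppose that $u \in H^1_f(k, W)$ and $u' \in H^1_f(k, W^\vee)$ are both non-zero. Let $\VV$ be the $\Q_p$-span of $(u, u')(\Omega_\psi)$. The finite normal subgroup $P$ has no invariants on any of our modules, so $H^1(\cG, \cdot)$ vanishes on them and restriction to $\Omega_\psi$ is injective. As $\VV$ is a direct summand, it follows that $(u, u') \in H^1_f(k, \VV)$. By Proposition \ref{pSpan}, the quadratic forms $(t, t') \mapsto \mathrm{Tr}_{\mathbb{K}/\Q_p}(\lambda \, t'(t))$ vanish on $\VV$ for all $\lambda \in \mathbb{K}$.

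Hence $t'(t)$ vanishes on $\VV$, and so on $\mathbb{K}\VV$. Thus $\mathbb{K}\VV$ is a proper submodule of $W \oplus W^\vee$ that surjects onto both summands. It is therefore the graph of an isomorphism $\iota: W \to W^\vee$. This isomorphism is alternating, and $u' = \iota(u)$. Since $\iota$ is unique up to a scalar and $u'$ was arbitrary, both Selmer groups have dimension $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tAV}]
Take $V := V_pA \otimes \overline{\Q}_p$, which is semisimple by Faltings' theorem. The space $H^1_f(L, V_pA)$ contains $A(L) \otimes \Q_p$, and its dimension is the $p^\infty$-Selmer corank. The multiplicity of $\rho^\ast$ in it is $\dim H^1_f(k, V \otimes (\rho \circ \psi))$.

Let $W$ be a constituent of this twist. By global duality,
\[
\dim H^1_f(k, W) - \dim H^1_f(k, W^\vee) = \sum_{v \mid p} \dim D_{\mathrm{dR}, v}(W)/\mathrm{Fil}^0 - \sum_{v \mid \infty} \dim W^{G_v}.
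\]
Both sums equal $\frac{1}{2} [k : \Q] \dim W$. For the first, the Hodge--Tate weights are $0$ and $1$, and $\det W$ is an algebraic Hecke character of weight $-\dim W$. For the second, Faltings' theorem shows that $W$ is cut out by endomorphisms of $\mathrm{Res}_{L/k} A$, and complex conjugation exchanges the two halves of the Hodge decomposition. So Theorem \ref{tMain} gives $\dim H^1_f(k, W) \leq 1$, with equality only if $W$ is symplectic.

In case (a), the representation $V$ is irreducible on every open subgroup, again by Faltings. Hence $V \otimes (\rho \circ \psi)$ is irreducible, and it is symplectic exactly when $\rho$ is orthogonal. In case (b), the element $z$ acts on $W$ by a scalar of odd order $p$ and trivially on $\Q_p(1)$. So $W$ is not symplectic, and only cyclotomic characters occur in $H^1_f(L, V_pA)$.
\end{proof}

\end{document}
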